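# Percolation at exceptional times in critical mobile ad-hoc networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the dynamic Boolean model at its critical density: the points of a Poisson process in $\mathbb R^d$ move independently and are linked when their distance is at most one. Let $\sigma(t)$ be the typical displacement in time $t$. We prove that in every dimension $d\ge2$ an infinite cluster appears at a dense set of random times, provided $\int_0\sigma(t)^{-2}\,dt<\infty$.

In high dimensions the condition $\int_0\sigma(t)^{-1}\,dt<\infty$ suffices. In particular, Brownian particles then percolate on a set of exceptional times of Hausdorff dimension exactly $1/2$, although critical dynamical percolation on high-dimensional lattices has no exceptional times. For Brownian motion in the remaining dimensions our criterion fails by a logarithm. There we show that, with probability bounded below, the origin is connected to distance $r$ within time $\log r$. The proofs rest on a two-time estimate for the cluster size that uses no planar input.

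## 1. Introduction and main results

### 1.1. Background and goals

In a *mobile ad-hoc network*, a message travels along a chain of participants, each within radio range of the next. Such chains form and break as the participants move. The standard mathematical description is the *dynamic Boolean model* of van den Berg, Meester and White [4], also called the mobile geometric graph [19].

Döring, Faraud and König [7] measured the quality of a large network by the total time during which two given participants are connected. They bounded its limit by time integrals of the static percolation probability, and they identified the critical density $\lambda_c$ as the case in which their bounds may differ.

The total connection time depends, in expectation, only on the law of the network at a fixed time. But a sender whose message is relayed instantly needs only one moment at which a route exists. This leads to the question studied here: *does a network of critical density ever percolate?*

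Away from $\lambda_c$ the answer is known. Under mild conditions on the movement, a subcritical network never percolates and a supercritical one always does [4]. At criticality, most of what is known concerns *dynamical percolation* on lattices, where edges or sites are resampled independently. Häggström, Peres and Steif [10] proved that there are no exceptional times on $\mathbb Z^d$ for $d\ge19$. In the plane such times exist, by the work of Schramm and Steif [21] and Garban, Pete and Schramm [8]; see [9] for certain exclusion dynamics. These existence proofs rely on planar crossing estimates, as do the unconditional noise sensitivity results for the Boolean model in [3, 16]. We know of no short-range Euclidean model in dimension $d\ge3$ for which exceptional times of percolation have been established.

We prove that the critical network percolates at some times in every dimension, for movements that are slightly rougher than Brownian motion. In high dimensions we cover Brownian motion itself and determine the dimension of the set of these times. The answer there is the opposite of the one for the lattice.

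### 1.2. Percolation times at the critical density

Let $d\ge2$, and let $\eta$ be a Poisson process in $\mathbb R^d$ with intensity $\lambda$. We normalise the communication radius to one. For $x,y\in\mathbb R^d$ we write $x\leftrightarrow y$ if there is a chain $x=x_0,x_1,\dots,x_{m+1}=y$ with $m\ge0$, $x_1,\dots,x_m\in\eta$ and $|x_i-x_{i-1}|\le1$ for all $i$. We put
$$
\mathcal R_x=\{y\in\mathbb R^d: x\leftrightarrow y\},\qquad V_x=|\mathcal R_x|,\qquad V=V_0,\qquad \chi(\lambda)=\mathbb E[V].
$$
We call $V$ the *reach* of the origin. It is the volume of the region to which the origin can send a message. The critical intensity for the existence of an infinite cluster is denoted by $\lambda_c$.

Each participant $x\in\eta$ follows the path $x+X^{(x)}_t$, where the $X^{(x)}$ are independent copies of a process $X$. The configuration $\eta_t$ at time $t$ is again a Poisson process with intensity $\lambda$.

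**Assumption 1.1 (The movement scheme).**

(i) $X$ has continuous paths, $X_0=0$, and $\mathbb E\sup_{t\le T}|X_t|^d<\infty$ for all $T$.

(ii) There are $\kappa>0$ and a measurable function $\sigma:(0,1]\to(0,1]$ with the following property. For all $s\ge0$ and $t\in(0,1]$, the law of $X_{s+t}-X_s$ dominates $\kappa\,\sigma(t)^{-d}$ times the Lebesgue measure on some ball of radius $\sigma(t)$.

We do not assume the Markov property. By (i), only finitely many participants visit a bounded set in a bounded time interval. Brownian motion satisfies the assumption with $\sigma(t)=\sqrt t$.

Our main object is the set of *percolation times*
$$
\mathcal T=\{t\ge0:\ \eta_t\text{ has an infinite cluster}\}.
$$
Fix a dimension $d_0>8$ from which on the lace expansion results of [11] apply (see Section 2.1), and put
$$
a=2\quad\text{if }2\le d<d_0,\qquad a=1\quad\text{if }d\ge d_0 .
$$

**Theorem 1.2.** *Let $d\ge2$ and $\lambda=\lambda_c$, and let Assumption 1.1 hold. Suppose that, for some $b\in[0,1)$,*
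$$
\int_0^1 t^{-b}\,\sigma(t)^{-a}\,dt<\infty. \tag{1.1}
$$
*Then, almost surely, for every interval $I\subset[0,\infty)$ of positive length, the set $\mathcal T\cap I$ is non-empty and has Hausdorff dimension at least $b$.*

The theorem follows from an estimate that holds uniformly up to the critical point.

**Theorem 1.3 (Two-time estimate).** *Let $d\ge2$, $\lambda\in[\lambda_c/2,\lambda_c)$ and $\sigma\in(0,1]$. Let $\eta'$ arise from $\eta$ by i.i.d. displacements whose law dominates $\kappa\sigma^{-d}$ times the Lebesgue measure on some ball of radius $\sigma$. Then*
$$
\mathbb E\big[V(\eta)V(\eta')\big]\le C\,\sigma^{-a}\,\chi(\lambda)^2, \tag{1.2}
$$
*where $C$ depends only on $d$ and $\kappa$.*

Thus an arbitrarily small displacement makes the two reaches uncorrelated up to a constant factor, however close $\lambda$ is to $\lambda_c$. Both theorems are proved in Section 2.

### 1.3. Discussion

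#### 1.3.1. Are the times exceptional?

If the static model has no infinite cluster at $\lambda_c$, then $\mathcal T$ has Lebesgue measure zero, and its elements are invisible to the connection time of [7]. This absence of percolation is known for $d=2$ [18] and for $d\ge d_0$ [11], and it is expected for all $d$. For Bernoulli percolation on $\mathbb Z^d$ it was recently proved in all dimensions, through the reduction of Kozma and Nitzan [15]; see [5]. Our proofs do not use it.

#### 1.3.2. Where does the estimate come from?

The proof has three parts.

The first concerns resampling. The Schramm–Steif inequality [21] bounds the Fourier weights of a function that is computed by an algorithm which is unlikely to read any given input. We write $V=\int\mathbf 1\{0\leftrightarrow w\}\,dw$ and explore the cluster of $w$, not that of the origin. The revealments then integrate over $w$ to a multiple of $\chi$, so the weight of $V$ at level $j$ is at most $Cj\chi^2$. The right side is the square of the mean, and for this reason no quasi-multiplicativity of arm probabilities is needed. Exploring from the target is borrowed from Hutchcroft's use of a ghost field in the OSSS inequality [12]. Versions of the Schramm–Steif inequality for Poisson processes and random graphs appear in [16, 20].

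The second part shows that a displacement of size $\sigma$ decorrelates $V$ at least as much as resampling a fraction $c\sigma$ of the participants. This is a comparison of pivotal events in the spirit of Aizenman and Grimmett [1], carried out for quadratic forms. It explains the contrast with [10]: in time $t$, Brownian motion changes a fraction $\sqrt t$ of the links, and independent resampling only a fraction $t$. Jonasson and Steif [14] observed a related difference in the circle covering problem.

The third part gains a power of $\sigma$ in high dimensions, by averaging over one step of the connection before applying the first part. The passage from (1.2) to exceptional times is the second moment method of [10, 21].

#### 1.3.3. What remains open?

For Brownian motion and $d<d_0$, the integral in (1.1) with $b=0$ diverges logarithmically. **We do not prove that Brownian exceptional times exist in these dimensions.** Any additional roughness such as $\sigma(t)\asymp\sqrt t\,\log(e/t)$ is enough, and Theorem 1.5 states what we obtain for Brownian motion itself. We conjecture that (1.2) holds with $a=1$ in every dimension.

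### 1.4. Further investigations for Brownian and related movements

Fractional Brownian motion with Hurst index $H\in(0,1)$ and independent coordinates satisfies Assumption 1.1 with $\sigma(t)=t^H$. For this family our criterion is sharp in high dimensions.

**Theorem 1.4.** *Let $\lambda=\lambda_c$. The following statements hold almost surely.*

*(i) If $d\ge2$ and $X$ is fractional Brownian motion with $H<1/2$, then $\mathcal T$ is dense and $\dim_{\rm H}\mathcal T\ge1-2H$.*

*(ii) If $d\ge d_0$ and $X$ is fractional Brownian motion with $H\in(0,1)$, then $\mathcal T$ is dense and $\dim_{\rm H}\mathcal T=1-H$. For Brownian motion the dimension is $1/2$.*

*(iii) If $d\ge d_0$ and the speed of $X$ is bounded by a constant, then $\mathcal T$ is at most countable.*

Part (iii) covers movements of random waypoint type with bounded velocities, as considered in [7].

**Theorem 1.5 (Logarithmic waiting time).** *Let $d\ge2$ and $\lambda=\lambda_c$, and let $X$ be Brownian motion. There is $c=c(d)>0$ such that, for all $n\ge2$ and $T>0$,*
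$$
\mathbb P\Big(\sup_{t\le T}V(\eta_t)\ge n\Big)\ge c\,\min\Big\{1,\frac{T}{\log n}\Big\}.
$$

At a fixed time, the probability of $\{V\ge n\}$ is expected to decay as a power of $n$. Theorems 1.4 and 1.5 are proved in Section 3.

## 2. Proof of Theorems 1.2 and 1.3

Constants $c,C\in(0,\infty)$ depend only on $d$ and $\kappa$ and may change from line to line. In Sections 2.2–2.4 we fix $\lambda\in[\lambda_c/2,\lambda_c)$ and write $\chi=\chi(\lambda)$. The volume of the unit ball is $v_d$.

### 2.1. Static continuum percolation

Put $\tau(x)=\mathbb P(0\leftrightarrow x)$, so that $\chi=\int\tau\ge v_d$. The expected number of points in the cluster of an added point is $1+\lambda\chi$. It is known that
$$
\chi(\lambda)<\infty\ \text{ for }\lambda<\lambda_c,\qquad \chi(\lambda)\to\infty\ \text{ as }\lambda\uparrow\lambda_c; \tag{2.1}
$$
see [18], and [11, Theorem 1.3 and the comment after it]. By the monotone coupling and dominated convergence, $\chi$ is continuous on $(0,\lambda_c)$.

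We need the tree-graph bound of [2]:
$$
\mathbb P(w\leftrightarrow y,\ w\leftrightarrow y')\le\tau(y-w)\tau(y'-w)+\lambda\int\tau(x-w)\tau(y-x)\tau(y'-x)\,dx. \tag{2.2}
$$
Indeed, either two connecting chains share no point of $\eta$, or some $x\in\eta$ has disjoint chains to $w$, $y$ and $y'$. The BK inequality [18] and the Mecke formula [17] then give (2.2). In particular,
$$
\mathbb E[V^2]\le(1+\lambda\chi)\chi^2. \tag{2.3}
$$

For $d\ge d_0$, Theorems 1.2 and 1.3 of [11] give, uniformly in $\lambda\in[\lambda_c/2,\lambda_c)$,
$$
\chi(\lambda)\le\frac{C}{\lambda_c-\lambda},\qquad|\hat\tau(k)|\le C(1+|k|^{-2}),\qquad\tau^{*3}(0)\le C. \tag{2.4}
$$
By monotonicity the first bound holds for all $\lambda<\lambda_c$.

On $\{0\leftrightarrow x\}$, the set $\mathcal R_0$ contains a unit ball centred within distance one of $x$. Hence $\tau*\tau(x)\ge\int_{B(x,1)}\tau\ge c\,\tau(x)$, and so $\int\tau^2\le C\tau^{*3}(0)$. Since $d>8$, Plancherel's theorem and (2.4) yield
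$$
\tau^{*4}(0)\le C\int_{|k|\le1}|k|^{-8}\,dk+C\int\hat\tau^2\le C. \tag{2.5}
$$

Next we introduce some operators on $L^2(\mathbb P)$. Its inner product is written $\langle\cdot,\cdot\rangle$, and inequalities between operators refer to their quadratic forms.

For a contraction $q$ of $L^2(\mathbb R^d)$, let $\Gamma(q)$ act on the $n$th Wiener–Itô chaos as $q^{\otimes n}$; see [17, Chapter 18] for the chaos expansion. If $0\le q\le q'$, then $\Gamma(q)\le\Gamma(q')$. If $q$ is a Markov kernel preserving Lebesgue measure, then $\Gamma(q)$ is the transition operator that moves the points independently according to $q$. Similarly,
$$
S_\varepsilon=\Gamma\big((1-\varepsilon)I\big)
$$
is the transition operator that deletes each point with probability $\varepsilon$ and adds an independent Poisson process of intensity $\varepsilon\lambda$. Both identities are immediate on the exponential functionals, which span a dense subspace.

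Partition $\mathbb R^d$ into the *cubes* $C_z=4z+[0,4)^d$, $z\in\mathbb Z^d$. The restrictions of $\eta$ to the cubes are independent. Let $E_z$ be the operator that integrates out the configuration in $C_z$. Let $N_z$ be the number operator of $C_z$, given by
$$
\langle F,N_zF\rangle=\lambda\int_{C_z}\mathbb E\big[(F(\eta\cup\{x\})-F(\eta))^2\big]\,dx .
$$
Its spectrum is $\{0,1,2,\dots\}$, and its kernel is the range of $E_z$. Therefore
$$
S_\varepsilon=\bigotimes_z(1-\varepsilon)^{N_z}\le\bigotimes_z\big((1-\varepsilon)I+\varepsilon E_z\big)=:T_\varepsilon. \tag{2.6}
$$
Finally, let $F=\sum_SF_S$ be the Hoeffding decomposition with respect to the cubes, indexed by the finite sets $S\subset\mathbb Z^d$, and put $\Pi_jF=\sum_{|S|=j}F_S$. Then $T_\varepsilon=\sum_j(1-\varepsilon)^j\Pi_j$.

### 2.2. The reach under resampling

**Proposition 2.1.** *Let $\alpha$ be a finite measure on $\mathbb R^d$, and put $\Phi=\int V_y\,\alpha(dy)$ and $\Phi_w=\alpha(\mathcal R_w)$. For $\varepsilon\in(0,1]$,*
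$$
\langle\Phi,S_\varepsilon\Phi\rangle\le(\mathbb E\Phi)^2+C\chi\,\varepsilon^{-2}\int\mathbb E[\Phi_w^2]\,dw .
$$
*In particular, $\langle V,S_\varepsilon V\rangle\le C\varepsilon^{-2}\chi^2$.*

We explore the cluster of $w\in\mathbb R^d$ as follows. First reveal the cubes that meet the closed unit ball around $w$. Then, one at a time, reveal the cubes that meet the closed unit ball around a point already known to be connected to $w$. Since $\lambda<\lambda_c$, this terminates almost surely.

Let $Z_w$ be the index set of the revealed cubes, and let $\mathcal F_w$ be generated by $Z_w$ and the contents of these cubes. The revealed cubes are those that meet $\mathcal R_w$, and $\mathcal R_w$ is determined by $\mathcal F_w$. Given $\mathcal F_w$, the remaining cubes are independent and have their original law.

If $z\in Z_w$, then $\mathcal R_w$ contains a unit ball inside the $2$-neighbourhood $C_z^+$ of $C_z$. Consequently
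$$
\int\mathbb P(z\in Z_w)\,dw\le v_d^{-1}\int_{C_z^+}\int\tau(y-w)\,dw\,dy\le C\chi. \tag{2.7}
$$

The next lemma is the argument of Schramm and Steif, integrated over $w$.

**Lemma 2.2.** *If $g=\Pi_jg$ with $j\ge1$, then $\int\mathbb E\big[\mathbb E(g\mid\mathcal F_w)^2\big]\,dw\le Cj\chi\,\|g\|^2$.*

*Proof.* Condition on $\mathcal F_w$, and take the Hoeffding decomposition of $g$ in the unrevealed cubes. Its constant term is $\mathbb E(g\mid\mathcal F_w)$. If $|S|=j$ and $S\cap Z_w=\emptyset$, its component indexed by $S$ is $g_S$, because $S$ is contained in no other set of size $j$. By orthogonality,
$$
\mathbb E(g^2\mid\mathcal F_w)\ge\mathbb E(g\mid\mathcal F_w)^2+\sum_{|S|=j}\|g_S\|^2\,\mathbf 1\{S\cap Z_w=\emptyset\}.
$$
Taking expectations gives
$$
\mathbb E\big[\mathbb E(g\mid\mathcal F_w)^2\big]\le\sum_{|S|=j}\|g_S\|^2\,\mathbb P(S\cap Z_w\ne\emptyset).
$$
Now use a union bound over $z\in S$, integrate over $w$ and apply (2.7). ∎

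*Proof of Proposition 2.1.* By (2.3), $\Phi\in L^2(\mathbb P)$. Since $\leftrightarrow$ is symmetric, $\Phi=\int\Phi_w\,dw$, and $\Phi_w$ is $\mathcal F_w$-measurable. For $g=\Pi_j\Phi$ with $j\ge1$, the Cauchy–Schwarz inequality and Lemma 2.2 give
$$
\|g\|^2=\int\mathbb E\big[\mathbb E(g\mid\mathcal F_w)\,\Phi_w\big]\,dw\le(Cj\chi)^{1/2}\,\|g\|\Big(\int\mathbb E[\Phi_w^2]\,dw\Big)^{1/2}.
$$
Hence $\|\Pi_j\Phi\|^2\le Cj\chi\int\mathbb E[\Phi_w^2]\,dw$. The first claim follows from (2.6) and $\sum_jj(1-\varepsilon)^j\le\varepsilon^{-2}$. For the second, take $\alpha=\delta_0$, so that $\int\mathbb E[\Phi_w^2]\,dw=\chi$. ∎

### 2.3. Comparison of movement and resampling

**Proposition 2.3.** *In the setting of Theorem 1.3, there is $c\in(0,1]$ such that*
$$
\mathbb E[V(\eta)V(\eta')]\le C\,\langle V,S_{c\sigma}V\rangle .
$$

It is convenient to replace $V$ by
$$
f=\sum_{u\in\mathbb Z^d}F_u,\qquad F_u=\mathbf 1\{0\leftrightarrow x\text{ for some }x\in\eta\cap C_u\}.
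$$
Clearly $f\le CV$ and $V\le C(1+f)$. Since $\langle V,S_\varepsilon V\rangle\ge\chi^2\ge v_d^2$, it suffices to prove
$$
\mathbb E[f(\eta)f(\eta')]\le\langle f,S_{c\sigma}f\rangle. \tag{2.8}
$$
By monotone convergence we may replace $f(\eta)$ by $f(\eta\cap B)$, where $B$ is a finite union of cubes, provided that $c$ does not depend on $B$. We do so without changing the notation. Only the cubes in $B$ matter below.

We first reduce the displacement to a movement inside the cubes. Let $p$ be its transition operator on $L^2(\mathbb R^d)$. Put $\kappa_1=2^{-d-1}\kappa^2v_d$ and
$$
\ell\phi(x)=\kappa_1\sigma^{-d}\int_{B(x,\sigma)\cap C(x)}\big(\phi(x)-\phi(x')\big)\,dx',
$$
where $C(x)$ is the cube containing $x$. Since $\kappa v_d\le1$, we have $\kappa_1v_d\le1/2$. Thus $1-\ell$ is a symmetric Markov kernel and $0\le\ell\le1$.

The law of the difference of two independent displacements dominates $2\kappa_1\sigma^{-d}$ times the Lebesgue measure on $B(0,\sigma)$. Comparing Dirichlet forms gives $1-p^*p\ge2\ell$. Taking Fourier transforms in each chaos and using $|\hat p|\le(1+|\hat p|^2)/2$, we obtain
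$$
\mathbb E[f(\eta)f(\eta')]=\langle f,\Gamma(p)f\rangle\le\Big\langle f,\Gamma\Big(\frac{1+p^*p}2\Big)f\Big\rangle\le\langle f,\Gamma(1-\ell)f\rangle .
$$
The kernel $1-\ell$ keeps every point in its cube, so $\Gamma(1-\ell)=\bigotimes_zG_z$ with $0\le G_z\le I$. Put $J_z=(I+G_z)/2$. This is a symmetric Markov operator with $I/2\le J_z\le I$ and $G_z\le J_z$. Hence
$$
\mathbb E[f(\eta)f(\eta')]\le\Big\langle f,\bigotimes_zJ_z\,f\Big\rangle. \tag{2.9}
$$

We shall exchange the operators $J_z$ one cube at a time. Fix a cube $A=C_z$, and let $\Lambda$ be either $A$ or the block of $3^d$ cubes centred at $A$. Let $Q$ be a tensor product of symmetric, positive semidefinite Markov operators, one for each cube outside $\Lambda$.

On functions of the configuration outside $\Lambda$, consider the Hilbert seminorm $\|\phi\|_Q=\langle\phi,Q\phi\rangle^{1/2}$. Since $Q$ is Markov,
$$
0\le\phi\le\psi\quad\Longrightarrow\quad\|\phi\|_Q\le\|\psi\|_Q. \tag{2.10}
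$$
For a configuration $\zeta$ in $\Lambda$, define two functions of the outside configuration by
$$
W(\zeta)=f(\zeta\cup\,\cdot\,),\qquad\Delta(\zeta)=W(\zeta)-W(\zeta\setminus A)\ge0 .
$$
If an operator $K$ acts only on the configuration in $\Lambda$, then $\langle f,KQf\rangle$ is the quadratic form of $K$ at the vector-valued function $W$. Below, $\zeta=\eta\cap\Lambda$.

**Lemma 2.4.** *There is $n_0=n_0(d)$ such that*
$$
\mathbb E\big[(1+|\zeta|)\,\|\Delta(\zeta)\|_Q^2\big]\le C\,\mathbb E\big[\|\Delta(\zeta)\|_Q^2;\ |\zeta|\le n_0\big].
$$

*Proof.* Fix an outside configuration $\xi$, and suppose that $F_u(\zeta\cup\xi)=1$ and $F_u((\zeta\setminus A)\cup\xi)=0$. Take a shortest chain that realises the first event. Its non-consecutive points are at distance larger than one, so the set $\zeta'$ of its points in $\Lambda$ has at most $n_0(d)$ elements. Then $F_u(\zeta'\cup\xi)=1$, and $F_u((\zeta'\setminus A)\cup\xi)=0$ by monotonicity. Summing over $u$, we obtain the pointwise bound
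$$
\Delta(\zeta)\le\sum_{\zeta'\subset\zeta,\ |\zeta'|\le n_0}\Delta(\zeta').
$$
By (2.10) and the Cauchy–Schwarz inequality,
$$
\|\Delta(\zeta)\|_Q^2\le(1+|\zeta|)^{n_0}\sum_{\zeta'\subset\zeta,\ |\zeta'|\le n_0}\|\Delta(\zeta')\|_Q^2 .
$$
The Mecke formula now bounds the left side of the lemma by
$$
\sum_{n\le n_0}\mathbb E\big[(1+n+|\zeta|)^{n_0+1}\big]\,\frac{\lambda^n}{n!}\int_{\Lambda^n}\|\Delta(\{x_1,\dots,x_n\})\|_Q^2\,dx .
$$
The expectations are bounded by a constant. The remaining factor equals $e^{\lambda|\Lambda|}\,\mathbb E[\|\Delta(\zeta)\|_Q^2;\,|\zeta|=n]$. ∎

**Lemma 2.5.** *(i) If $\Lambda$ is the block, then $\langle f,(I-E_z)Qf\rangle\le C\sigma^{-1}\langle f,(I-J_z)Qf\rangle$.*

*(ii) If $\Lambda=A$, then $\langle f,N_zQf\rangle\le C\,\langle f,(I-E_z)Qf\rangle$.*

*Proof.* (i) Since $W(\zeta\setminus A)$ does not depend on the contents of $A$, the left side is at most $\mathbb E\|\Delta(\zeta)\|_Q^2$. By Lemma 2.4 we may restrict this expectation to $\{|\zeta|\le n_0\}$.

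Condition on $\zeta\setminus A$ and on $m=|\zeta\cap A|$, where $|\zeta|\le n_0$. Then $W$ is a function of $m$ independent uniform points $x_1,\dots,x_m$ of $A$. Let $A_0$ be the unit cube concentric with $A$. It is at distance larger than one from $A^{\rm c}$ and from the origin, which is not an interior point of any cube. If all $x_i$ lie in $A_0$, none of them is connected to the origin, and so $W=W(\zeta\setminus A)$. This event has probability $4^{-dm}$. Comparing $W$ with an independent copy and using the Efron–Stein inequality, we get, under the conditioning,
$$
\mathbb E\|\Delta\|_Q^2\le2\cdot4^{dm}\operatorname{Var}(W)\le C\sum_{i=1}^m\mathbb E\operatorname{Var}_{x_i}(W), \tag{2.11}
$$
where variances are taken with respect to $\|\cdot\|_Q$.

Fix all points except $x_i$, and let $\psi(x)$ be the value of $W$ when $x_i=x$. Points outside $\Lambda$ are too far away to be linked to $x$. Thus $\psi(x)$ depends only on which of at most $n_0$ fixed closed unit balls contain $x$, namely those around the origin and the other points of $\zeta$. Along any line segment in $A$, the function $\psi$ therefore changes its value at most $2n_0$ times.

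Put $M=\lceil4\sqrt d/\sigma\rceil$. For $x,y\in A$ let $y_k=x+(k/M)(y-x)$. At most $2n_0$ increments along these points are non-zero, so
$$
\|\psi(x)-\psi(y)\|_Q^2\le2n_0\sum_{k=0}^{M-1}\|\psi(y_{k+1})-\psi(y_k)\|_Q^2 .
$$
The linear map $(x,y)\mapsto(y_k,y_{k+1})$ has Jacobian $M^{-d}$, and $|y_{k+1}-y_k|\le\sigma$. Integrating over $A^2$ gives
$$
\operatorname{Var}(\psi)\le CM^{d+1}\iint_{x,x'\in A,\ |x-x'|\le\sigma}\|\psi(x)-\psi(x')\|_Q^2\,dx\,dx'\le\frac C\sigma\,\langle\psi,\ell\psi\rangle. \tag{2.12}
$$

On configurations with $m$ points in $A$, the operator $G_z$ acts as $(1-\ell)^{\otimes m}$. Since $0\le\ell\le1$, the operator $\ell$ acting on $x_i$ is at most $I-G_z=2(I-J_z)$. Insert (2.12) into (2.11) and average over the conditioning. This proves (i).

(ii) We have $0\le W(\zeta\cup\{x\})-W(\zeta)\le\Delta(\zeta\cup\{x\})$ for $x\in A$. By (2.10), the Mecke formula and Lemma 2.4,
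$$
\langle f,N_zQf\rangle\le\mathbb E\big[|\zeta|\,\|\Delta(\zeta)\|_Q^2\big]\le C\,\mathbb E\|\Delta(\zeta)\|_Q^2 .
$$
If $\zeta'$ is an independent copy of $\zeta$, then
$$
2\langle f,(I-E_z)Qf\rangle=\mathbb E\|W(\zeta)-W(\zeta')\|_Q^2\ge\mathbb P(\zeta'=\emptyset)\,\mathbb E\|\Delta(\zeta)\|_Q^2 .
$$
Since $\mathbb P(\zeta'=\emptyset)\ge c$, this proves (ii). ∎

*Proof of Proposition 2.3.* Let $\varepsilon_1=c_1\sigma$ with $c_1\le1/2$ to be chosen, and put $K_z=I-\varepsilon_1(I-E_z)$. In (2.9), replace $J_z$ by $K_z$, one cube after the other.

At each step, every other cube carries a symmetric Markov operator between $I/2$ and $I$. Let $Q'$ be the product of these operators over the $3^d-1$ neighbours of $C_z$, and let $Q$ be the product over the remaining cubes. Then $2^{-3^d}I\le Q'\le I$, and the quadratic form changes by
$$
\langle f,(K_z-J_z)Q'Qf\rangle\ge2^{-3^d}\langle f,(I-J_z)Qf\rangle-\varepsilon_1\langle f,(I-E_z)Qf\rangle .
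$$
By Lemma 2.5(i), this is non-negative if $c_1$ is small enough.

In a second pass, replace $K_z$ by $(1-\varepsilon)^{N_z}$, where $\varepsilon=c_2\varepsilon_1$. We have
$$
(1-\varepsilon)^{N_z}-K_z\ge\varepsilon_1(I-E_z)-\varepsilon N_z .
$$
By Lemma 2.5(ii), no replacement decreases the quadratic form if $c_2$ is small enough. After both passes we have reached $\langle f,S_\varepsilon f\rangle$, which proves (2.8). ∎

### 2.4. The improvement in high dimensions

**Proposition 2.6.** *If $d\ge d_0$, then $\langle V,S_\varepsilon V\rangle\le C\varepsilon^{-1}\chi^2$ for all $\varepsilon\in(0,1]$.*

*Proof.* Write $\eta=\eta^-\cup\eta^+$, with independent Poisson processes of intensities $(1-\varepsilon)\lambda$ and $\varepsilon\lambda$. For every $F\in L^2(\mathbb P)$,
$$
\langle F,S_\varepsilon F\rangle=\mathbb E\big[\mathbb E(F\mid\eta^-)^2\big]. \tag{2.13}
$$
Let $D$ be the set $\mathcal R_0$ for the configuration $\eta^-$, and put $\chi_-=\mathbb E|D|$. By (2.4), $\chi_-\le\min\{\chi,C/\varepsilon\}$.

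Suppose that $w\notin D$ and $0\leftrightarrow w$ in $\eta$. Let $y$ be the last vertex of a connecting chain that lies in $D$. It is neither the origin nor a point of $\eta^-$, since otherwise the next vertex would also lie in $D$. Thus $y\in\eta^+$, and $y\leftrightarrow w$ in $\eta\setminus D$. It follows that
$$
V(\eta)\le|D|+\sum_{y\in\eta^+\cap D}V_y(\eta\setminus D). \tag{2.14}
$$

Given the cluster of the origin in $\eta^-$, the configuration $\eta^-\setminus D$ is a Poisson process on $D^{\rm c}$. Complete it by a fresh Poisson process of intensity $(1-\varepsilon)\lambda$ on $D$. The result $\tilde\eta$ has the law of $\eta^-$ and is independent of $D$.

Put $\Phi^D=\int_DV_y\,dy$. In (2.14), first average over $\eta^+\cap D$, which is independent of $\eta^+\setminus D$, and then use that $V_y$ is increasing. This gives
$$
\mathbb E(V\mid\eta^-)\le|D|+\lambda\varepsilon\,\mathbb E\big(\Phi^D(\tilde\eta\cup\eta^+)\,\big|\,D,\tilde\eta\big).
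$$
Using (2.13) twice, we obtain
$$
\langle V,S_\varepsilon V\rangle\le2\,\mathbb E|D|^2+2\lambda^2\varepsilon^2\,\mathbb E\big[\langle\Phi^D,S_\varepsilon\Phi^D\rangle\big], \tag{2.15}
$$
where $D$ is held fixed in the inner product.

Apply Proposition 2.1 with $\alpha$ the Lebesgue measure on $D$. The integral of (2.2) over $w$ is $(1+\lambda\chi)\,\tau*\tau(y-y')$. Therefore
$$
\langle\Phi^D,S_\varepsilon\Phi^D\rangle\le\chi^2|D|^2+C\chi^2\varepsilon^{-2}\iint_{D^2}\tau*\tau(y-y')\,dy\,dy'.
$$
Now apply (2.2) to $\eta^-$, whose two-point function is at most $\tau$. Together with (2.5) this gives
$$
\mathbb E\iint_{D^2}\tau*\tau(y-y')\,dy\,dy'\le(1+\lambda\chi_-)\,\tau^{*4}(0)\le C\chi_- .
$$
Also $\mathbb E|D|^2\le C\chi_-^3$, by (2.3). Inserting these bounds into (2.15), we find
$$
\langle V,S_\varepsilon V\rangle\le C\big(\chi_-^3+\varepsilon^2\chi^2\chi_-^3+\chi^2\chi_-\big)\le C\varepsilon^{-1}\chi^2. \qquad∎
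$$

### 2.5. Finish of the proof

*Proof of Theorem 1.3.* Combine Proposition 2.3 with Proposition 2.1 if $a=2$, and with Proposition 2.6 if $a=1$. ∎

For $x\in\mathbb R^d$, let $\mathcal T_x$ be the set of times at which $\mathcal R_x$ is unbounded. Since the configurations are locally finite, $\mathcal T=\bigcup_{x\in\mathbb Q^d}\mathcal T_x$.

*Proof of Theorem 1.2.* It suffices to treat one compact interval $I$ with $0<|I|\le1$. Choose $\lambda_n\in[\lambda_c/2,\lambda_c)$ with $\lambda_n\uparrow\lambda_c$. Give each participant an independent uniform label in $[0,1]$. Let $\eta^n_t\subset\eta_t$ consist of the participants with label at most $\lambda_n/\lambda_c$, and define random measures on $I$ by
$$
m_n(dt)=\frac{V(\eta^n_t)}{\chi(\lambda_n)}\,dt .
$$
Then $\mathbb E\,m_n(I)=|I|$. For $s<t$, the pair $(\eta^n_s,\eta^n_t)$ is a Poisson process together with its displacement by independent copies of $X_t-X_s$. By Theorem 1.3 and (1.1), the energies
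$$
\mathcal E(m_n)=\iint|t-s|^{-b}\,m_n(ds)\,m_n(dt)\ge m_n(I)^2
$$
have uniformly bounded expectations.

By the Paley–Zygmund and Markov inequalities, there is $L<\infty$ such that the events
$$
\mathcal G_n=\{m_n(I)\ge|I|/2,\ \mathcal E(m_n)\le L\}
$$
have probabilities bounded away from zero. Hence $\mathcal G=\limsup_n\mathcal G_n$ has positive probability. On $\mathcal G$, a subsequence of $(m_n)$ converges weakly to a non-zero measure $m$. By lower semicontinuity, $\mathcal E(m)\le L$.

For $\rho>1$, let $I_\rho$ be the set of $t\in I$ at which, in $\eta_t$, the origin is connected to a participant at distance at least $\rho$. Such a connection can be realised inside $B(0,\rho+2)$, and only finitely many participants visit this ball during $I$. Since the paths are continuous and links are defined by weak inequalities, $I_\rho$ is closed.

For $t\in I\setminus I_\rho$ we have $V(\eta^n_t)\le v_d(\rho+1)^d$. Thus $m_n(I\setminus I_\rho)\to0$, by (2.1). The portmanteau theorem shows that $m$ is carried by $I_\rho$ for every $\rho$, and hence by $\mathcal T_0\cap I$. On $\mathcal G$, this set is therefore non-empty, and its Hausdorff dimension is at least $b$ by Frostman's criterion.

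The marked Poisson process of participants is ergodic under translations by $\mathbb Z^d$. So, almost surely, some translate of $\mathcal G$ occurs. ∎

## 3. Investigations for Brownian and related movements

### 3.1. Upper bounds in high dimensions

We need a static estimate slightly above the critical point. Its proof is the relative entropy argument of Dewan and Muirhead [6], as used by Hutchcroft [13].

**Lemma 3.1.** *Let $d\ge d_0$ and $\varepsilon\in(0,1/2]$. At intensity $(1+\varepsilon)\lambda_c$, the event $\mathcal A$ that the origin is connected to a point of $\eta$ at distance at least $\varepsilon^{-2}$ has probability at most $C\varepsilon$.*

*Proof.* Let $\mathbb P_\pm$ correspond to the intensities $\lambda_\pm=(1\pm\varepsilon)\lambda_c$. On $\mathcal A$ we have $V\ge c\varepsilon^{-2}$. Markov's inequality and (2.4) give $\mathbb P_-(\mathcal A)\le C\varepsilon^2\chi(\lambda_-)\le C\varepsilon$.

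Run the exploration of Section 2.2 from the origin, and stop it as soon as $\mathcal A$ is verified. It reveals at most $CV$ cubes. The relative entropy of the contents of one cube under $\mathbb P_-$ with respect to $\mathbb P_+$ is
$$
4^d\big(\lambda_-\log(\lambda_-/\lambda_+)-\lambda_-+\lambda_+\big)\le C\varepsilon^2 .
$$
By the chain rule, the relative entropy of the whole exploration is at most $C\varepsilon^2\chi(\lambda_-)\le C\varepsilon$. Relative entropy dominates the squared Hellinger distance, so
$$
\Big(\sqrt{\mathbb P_+(\mathcal A)}-\sqrt{\mathbb P_-(\mathcal A)}\Big)^2\le C\varepsilon .
$$
The claim follows. ∎

*Proof of Theorem 1.4.* Part (i), and the density and lower bound in part (ii), follow from Theorem 1.2, since (1.1) holds for all $0\le b<1-aH$. For the upper bounds it suffices to consider $\mathcal T_0\cap[0,T]$ for fixed $T$.

Let $I=[s,s+\delta]$, let $\varepsilon>0$ be small, and put $\rho=\varepsilon^{-2}$ and $\omega=\sup_{t\in I}|X_t-X_s|$. Call a participant *fast* if it visits $B(0,2\rho)$ during $I$ and its value of $\omega$ exceeds $\varepsilon$. The expected number of fast participants is at most $C\,\mathbb E[(2\rho+\omega)^d;\,\omega>\varepsilon]$.

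Suppose that $\mathcal T_0\cap I\ne\emptyset$ and that no participant is fast. Then at time $s$ there is a chain with links of length at most $1+2\varepsilon$ from the origin to a participant at distance at least $2\rho-2$. Rescale space by the factor $(1+2\varepsilon)^{-1}$. The intensity becomes $(1+\varepsilon')\lambda_c$ with $\varepsilon\le\varepsilon'\le C\varepsilon$, and the chain reaches distance at least $\rho\ge(\varepsilon')^{-2}$. By Lemma 3.1,
$$
\mathbb P(\mathcal T_0\cap I\ne\emptyset)\le C\varepsilon+C\,\mathbb E\big[(2\rho+\omega)^d;\ \omega>\varepsilon\big]. \tag{3.1}
$$

For fractional Brownian motion, the law of $\delta^{-H}\omega$ does not depend on $I$ and has all moments. Choose $\varepsilon=\delta^{H'}$ with $0<H'<H$. The last term in (3.1) is then smaller than every power of $\delta$. So the expected number of dyadic intervals of length $\delta$ that meet $\mathcal T_0\cap[0,T]$ is $O(\delta^{H'-1})$. This gives $\dim_{\rm H}\mathcal T_0\le1-H'$ almost surely, and letting $H'\uparrow H$ proves (ii).

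If the speed is at most $v$, choose $\varepsilon=v\delta$. The last term in (3.1) vanishes, and the expected number of these dyadic intervals stays bounded as $\delta\downarrow0$. By Fatou's lemma, $\mathcal T_0\cap[0,T]$ is almost surely finite. This proves (iii). ∎

### 3.2. Proof of Theorem 1.5

By (2.1) and the continuity of $\chi$, there is $\lambda\in[\lambda_c/2,\lambda_c)$ with $\chi=\chi(\lambda)=\max\{2n,\chi(\lambda_c/2)\}$. By monotonicity it suffices to prove the bound at this intensity.

Put $h(t)=\mathbb E[V(\eta_0)V(\eta_t)]=\langle V,\Gamma(p_t)V\rangle$, where $(p_t)$ is the heat semigroup. The operators $p_t$ are positive semidefinite and decrease in $t$, so $h$ is non-increasing. By (2.3), $h(t)\le C\chi^3$ for all $t$. By Theorem 1.3, $h(t)\le C\chi^2/t$ for $t\le1$.

The average $Y=T^{-1}\int_0^TV(\eta_t)\,dt$ has mean $\chi$, and
$$
\mathbb E[Y^2]\le\frac2T\int_0^Th(t)\,dt\le C\chi^2\Big(1+\frac{\log n}{T}\Big).
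$$
The Paley–Zygmund inequality gives $\mathbb P(Y\ge\chi/2)\ge c\min\{1,T/\log n\}$. Since $\sup_{t\le T}V(\eta_t)\ge Y$ and $\chi/2\ge n$, the proof is complete. ∎
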